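\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Tab}{\mathcal T}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Linear response for typical Sinai billiards]{Linear response away from equilibrium\\ for typical Sinai billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider dispersing billiards driven by small external forces, the main example being the periodic Lorentz gas with an electric field and a Gaussian thermostat. The steady state of this system is known to be differentiable at zero field. At nonzero field it is a singular measure, and it has been argued that the current is not differentiable there. We prove that for almost every finite horizon table of class $C^r$, $4\le r\le\infty$, the steady state is a continuously differentiable function of the field at \emph{every} sufficiently small field. For finite $r$ the derivative is H\"older continuous. In particular, a typical Lorentz gas has a continuous and positive differential conductivity near equilibrium. Here ``almost every'' is meant in the sense of prevalence. The proof shows that the effects of tangencies at different points of the scatterers cancel each other.
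\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A chaotic system is usually observed through its long-term averages, which are described by a physical measure. If these averages are differentiable functions of the parameters, the system is said to have linear response. Ruelle \cite{R97} established this property for smooth uniformly hyperbolic attractors, and Dolgopyat \cite{D04} for a class of partially hyperbolic systems; see \cite{Ba14} for a survey. Recently, Alves and Bahsoun \cite{AB26} obtained it for skew products with contracting fibres, including solenoids with intermittency. In their applications the base map has discontinuities, but its combinatorics does not depend on the parameter.

The problem changes when orbits are created and destroyed at the singularities as the parameter moves. For piecewise expanding interval maps this typically rules out linear response \cite{Ba07,BS08,DS18}, although a strong enough cusp can restore it \cite{BG24}. Ruelle \cite{R18} suggested that in higher dimensions the singularities, being spread over a set of positive dimension, may average out. Along these lines, Wormell \cite{W22} reduced the convergence of the response formula for Lozi maps to a mixing conjecture. Canestrari \cite{Can24,Can26} proved linear response for certain discontinuous perturbations of systems with a smooth invariant density, and for billiards with small holes.

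The basic mechanical model in which the question arises is the periodic Lorentz gas with an electric field $E$ and a Gaussian thermostat. Chernov, Eyink, Lebowitz and Sinai \cite{CELS93} constructed its steady state for small $E$, showed that it is singular for $E\ne0$, and proved Ohm's law, that is, differentiability of the current at $E=0$. Other forces and observables are treated in \cite{C01,C08,CK14}. These results differentiate at equilibrium, where the invariant measure is smooth. Away from equilibrium, the perturbation theory of Demers and Zhang \cite{DZ13} gives H\"older continuity. Bonetto, Daems and Lebowitz \cite{BDL00} found numerically, for circular scatterers, that the derivative of the current varies very irregularly. They argued that the discontinuities of the collision map make the current non-differentiable.

We prove that for almost every shape of the scatterers the opposite is true: the steady state is $C^1$ on a whole neighbourhood of zero field, with no exceptional values of the field. To our knowledge, this is the first proof of linear response at a singular steady state of a dispersing billiard.

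\subsection{General setup and main result}

Let $\mathbb T^2$ be the quotient of $\R^2$ by a lattice, and let $S$ be a disjoint union of finitely many copies of $\R/2\pi\mathbb Z$. Write $e(\alpha)=(\cos\alpha,\sin\alpha)$ and $e^\perp=e'$. A function $p\in C^r(S)$ with $R=p+p''>0$ is, on each circle, the support function of a strictly convex domain with $C^r$ boundary. The boundary point with outer normal $e(\alpha)$ is
\[
q(\alpha)=p(\alpha)e(\alpha)+p'(\alpha)e^\perp(\alpha),
\]
and $R(\alpha)$ is the radius of curvature there. These domains and their lattice translates are the \emph{scatterers}. We call $p$ a \emph{table} if the following finite horizon condition holds.
\begin{itemize}
\item[\textbf{(A1)}] \emph{The scatterers have disjoint closures, and every straight line meets the interior of one of them.}
\end{itemize}
The tables form an open subset $\Tab^r$ of $C^r(S)$. A particle reflects elastically at the scatterers, and between collisions it moves in $X=\mathbb T^2\times\R/2\pi\mathbb Z$ according to
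\begin{equation}\label{eq.motion}
\dot q=e(\theta),\qquad \dot\theta=f_t(q,\theta).
\end{equation}
\begin{itemize}
\item[\textbf{(A2)}] \emph{The force $f_t(q,\theta)$ is a $C^\infty$ function of $(t,q,\theta)\in\R^d\times X$, and $f_0=0$.}
\end{itemize}

An outgoing vector at a collision has coordinates $x=(\alpha,\varphi)$, where $\varphi=\theta-\alpha\in[-\pi/2,\pi/2]$. Let $T_t$ be the collision map and let $m$ be the probability measure proportional to $R\cos\varphi\,d\alpha\,d\varphi$. We use two known facts from \cite{C01,C08,DZ13}.
\begin{itemize}
\item[\textbf{(F1)}] \emph{For each $p\in\Tab^4$ there are $C>0$ and $\zeta<1$ such that, for all small $t$, the map $T_t$ has a unique SRB measure $\nu_t$, and
\[
\Big|\int\phi\circ T_t^n\,dm-\int\phi\,d\nu_t\Big|\le C\zeta^n
\]
whenever $\phi$ has $\frac12$-H\"older norm at most $1$ on each smoothness domain of $T_t$.}
\item[\textbf{(F2)}] \emph{There is $C>0$, locally uniform in $p\in\Tab^4$, such that for all small $t$, all $n\ge0$ and all Borel sets $Y$,
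\[
m(T_t^{-n}Y)\le C\sup_\Gamma|Y\cap\Gamma|.
\]
Here $\Gamma$ ranges over the $C^1$ graphs $\varphi=\varphi_\Gamma(\alpha)$ with $0\le\varphi_\Gamma'\le C$ over intervals of length at most $1$, and $|\cdot|$ is Lebesgue measure in $\alpha$.}
\end{itemize}
The first is exponential equidistribution. The second follows from the growth lemma, by which the images of $m$ are proper standard families. Its constants, including the admissible size of the force, depend on the table only through bounds on the curvature, its derivative and the free path.

For $\Phi\in C^2(X)$, let $\Phi_t(x)$ be the integral of $\Phi$ along the flight from $x$ to $T_tx$. Define elements of $C^2(X)^*$ by
\[
\Lambda_n(t)\Phi=\int\Phi_t\circ T_t^{n-1}\,dm,\qquad
\Lambda(t)\Phi=\int\Phi_t\,d\nu_t,\qquad
\mu_t(\Phi)=\frac{\Lambda(t)\Phi}{\Lambda(t)1}.
\]
The probability measure $\mu_t$ is the \emph{steady state}, that is, the physical measure of the flow. Since $\Phi_t$ is piecewise $\frac12$-H\"older, (F1) gives
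\begin{equation}\label{eq.mixing}
\|\Lambda_n(t)-\Lambda(t)\|\le C\zeta^n .
\end{equation}

Following \cite{HSY92}, a Borel subset of $C^r(S)$ is \emph{shy} if some compactly supported probability measure vanishes on all its translates. Shy sets have empty interior, and countable unions of shy sets are shy. A property holds for \emph{almost every} table if it holds outside a shy set.

\begin{maintheorem}\label{th.main}
Let $4\le r\le\infty$ and assume that \textup{(A2)} holds. For almost every $p\in\Tab^r$ there is $t_0>0$ such that, on the ball $|t|<t_0$,
\begin{enumerate}
\item the maps $t\mapsto\Lambda(t)$ and $t\mapsto\mu_t$ are of class $C^1$ with values in $C^2(X)^*$;
\item $\Lambda_n$ is of class $C^1$ for all large $n$, and $D\Lambda_n\to D\Lambda$ uniformly.
\end{enumerate}
If $r<\infty$, then the derivatives in \textup{(1)} are H\"older continuous and the convergence in \textup{(2)} is exponentially fast.
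\end{maintheorem}

The second item is a response formula: the response of the steady state is the limit of the responses of an ensemble started from the smooth measure.

\begin{remark}
The exceptional set of tables may depend on the family of forces. The theorem does not decide the question for any prescribed table, such as the circular ones of \cite{BDL00}, and it says nothing about second derivatives.
\end{remark}

\subsection{An abstract averaging result}

When $t$ moves by $h$, most trajectories can be continued smoothly. Those passing within distance about $h$ of a tangency may appear or disappear. They have mass of order $h$ per collision, and about $\log(1/h)$ collisions matter. A bound without cancellation therefore stops at $h\log(1/h)$, as for interval maps.

To find cancellation, we add to the table a sum of small independent bumps. A trajectory meets only logarithmically many of them. Hence, among several nearly tangent trajectories, one usually has at its tangency a bump that none of the others meets. The next result turns this observation into a bound on all moments. Such a bound is strong enough to control all values of $t$ at once.

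Fix a $C^\infty$ probability density $\varpi$ supported in $[-1,1]$, an integer $M\ge1$, and numbers $0<h\le\ell$, $0<\gamma\le1$ and $H>0$. Let $\xi=(\xi_i)_{i\in\mathbb I}$ be finitely many independent random variables with density $\ell^{-1}\varpi(\cdot/\ell)$. Let $(\Xi,P)$ be a measure space of mass at most $1$. To each $\omega\in\Xi$ we measurably assign a function $\Psi_\omega:\R\to[-1,1]$, an affine function $g_\omega(\xi)$ and an index $i(\omega)\in\mathbb I$.
\begin{itemize}
\item[\textbf{(B1)}] \emph{$\Psi_\omega$ vanishes outside $[-h,h]$, and $\int x^k\Psi_\omega(x)\,dx=0$ for $0\le k<M$.}
\item[\textbf{(B2)}] \emph{$|\partial g_\omega/\partial\xi_{i(\omega)}|\ge1/2$.}
\item[\textbf{(B3)}] \emph{For every $\xi\in[-\ell,\ell]^{\mathbb I}$ and $\omega'\in\Xi$,}
\[
P\{\omega:|g_\omega(\xi)|\le h\}\le H,\qquad
P\Big\{\omega:|g_\omega(\xi)|\le h,\ \frac{\partial g_{\omega'}}{\partial\xi_{i(\omega)}}\ne0\Big\}\le\gamma H .
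\]
\end{itemize}

\begin{maintheorem}\label{th.average}
Assume that \textup{(B1)--(B3)} hold, and let $U=\int\Psi_\omega(g_\omega(\xi))\,dP(\omega)$. Then, for every integer $N\ge1$,
\[
\mathbb E\,U^{2N}\le(2NH)^{2N}\gamma^N+C_MNH^{2N-1}(h/\ell)^M,
\]
where $C_M$ depends only on $M$ and $\varpi$.
\end{maintheorem}

The expectation that singularities average out comes from \cite{R18,W22}. Random perturbations at many scales were used by Tsujii \cite{T05} to obtain transversality for partially hyperbolic maps. The tridiagonal form of the linearised orbit equations, used in Section~\ref{se.chains}, is classical \cite{MM83}.

\subsection{Application: the electric current}

The thermostatted Lorentz gas with electric field $E\in\R^2$ and magnetic field $B\in\R$ corresponds to $t=(E,B)$ and
\[
f_t(q,\theta)=E\cdot e^\perp(\theta)+B .
\]
Its current is $J(E,B)=\int e(\theta)\,d\mu_t$.

\begin{maincorollary}\label{co.current}
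Let $4\le r\le\infty$. For almost every $p\in\Tab^r$, the current $J$ is of class $C^1$ near the origin, with H\"older derivative if $r<\infty$. Moreover, there is $c>0$ such that, for all small $E,E',B$,
\[
\big(J(E,B)-J(E',B)\big)\cdot(E-E')\ge c\,|E-E'|^2 .
\]
\end{maincorollary}

The first assertion is a special case of Theorem~\ref{th.main}. By \cite{CELS93}, the matrix $\partial_EJ(0,0)$ is a positive multiple of the diffusion matrix, which is positive definite. The second assertion then follows from the continuity of $\partial_EJ$.

Sections~\ref{se.chains} and~\ref{se.tangent} contain the geometric estimates. Theorem~\ref{th.average} is proved in Section~\ref{se.average}, and Theorem~\ref{th.main} in Section~\ref{se.response}.

\section{Continuation of trajectories}\label{se.chains}

In this section we show that a trajectory with prescribed endpoints depends smoothly on the force and on the table. The bounds are uniform in its length and in its angles of collision.

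Fix $p_0\in\Tab^4$. The parameter $z=(t,p)$ ranges over a small neighbourhood of $(0,p_0)$ in $\R^d\times C^4(S)$, which we shrink finitely many times. Constants $C,c>0$ may change from line to line. They depend neither on $z$ nor on the number of collisions.

\subsection{Free flights}\label{sub.free}

A \emph{free arc} is a solution of \eqref{eq.motion} in the plane, with the scatterers ignored. By (A1) and compactness, there are $L>0$ and a small $g_0>0$ such that every free arc of length $L$ enters some scatterer to depth greater than $g_0$. Two distinct scatterers are \emph{neighbours} if, for the table $p_0$, their distance is at most $L+1$. Fix $L'$ exceeding by $1$ the diameter of the union of any two neighbours. We only use arcs of length at most $L'$, and these are $C^2$ close to segments. Points $q,\tilde q$ near two neighbours are joined by a unique such arc. Its initial and final directions $\theta^+(q,\tilde q)$ and $\theta^-(q,\tilde q)$ are smooth in $(q,\tilde q,t)$.

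The \emph{gap} $g$ between an arc and a scatterer $O$ is the minimum along the arc of the signed distance to $O$, which is negative inside $O$. Where this distance is at least $-g_0$, all its critical points along the arc are nondegenerate minima, because the arc has small curvature. In particular, an arc leaving $O$ does not return to it. An arc that enters $O$ at angle $\varphi$ and is continued through $O$ has $|g|\asymp\cos^2\varphi$.

If $|g|\le g_0$ and the ends of the arc are not near $O$, the minimum is attained at a single vector
\[
x_\pm(\beta,g)=\big(q(\beta)+g\,e(\beta),\ \beta\pm\pi/2\big).
\]
We call $\beta\in S$ the \emph{tangency point}. If $y(s)$ parametrises the arc and $p$ is the support function of $O$, then $g$ is a nondegenerate critical value of $(s,\beta)\mapsto y(s)\cdot e(\beta)-p(\beta)$. Hence $g$ is a $C^2$ function of the arc and of $p$. For a fixed arc, its derivative in the direction $b\in C^4(S)$ is $-b(\beta)$.

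The vector field \eqref{eq.motion} has divergence $O(|t|)$, and reflections preserve its flux. The flux is a constant multiple of $m$ on the collision space, and equals $(1+O(|t|))\,d\beta\,dg$ on the surfaces $\{x_\pm(\beta,g)\}$. Thus, with $\eta=O(|t|)$,
\begin{equation}\label{eq.flux}
\text{transport along at most $n$ flights distorts the flux by a factor at most } e^{\eta n}.
\end{equation}
Reversed trajectories solve \eqref{eq.motion} with the force $-f_t(q,\theta+\pi)$. So all our estimates also hold in reversed time.

\subsection{Chains}

A \emph{chain} of length $n$ consists of scatterers $O_0,\dots,O_n$, consecutive ones being neighbours, and of points $q_i=q(\alpha_i)\in\partial O_i$ joined by free arcs. We require that the arcs leave and reach these points on the outer side, so that $\cos\varphi_i\ge0$. We also require the reflection law
\[
G_i:=\theta^-(q_{i-1},q_i)+\theta^+(q_i,q_{i+1})-2\alpha_i-\pi=0 \pmod{2\pi},\qquad 0<i<n .
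\]
The arcs may cross other scatterers, and we identify chains that differ by a lattice translation. The \emph{gaps of the chain} are those between each arc and the scatterers other than its two ends. A chain is a true trajectory without tangencies exactly when all its cosines and gaps are positive.

We allow two kinds of ends. At a \emph{fixed} end, the angle $\alpha_0$ or $\alpha_n$ is prescribed. At a \emph{tangent} end with offset $g$, where $|g|\le g_0$, the arc instead starts or stops at $x_\pm(\alpha_k,g)$, with $k\in\{0,n\}$ and a given sign. In that case $\alpha_k$ is an unknown, and we add the equation $G_k=0$, where $G_k$ is the direction of the arc at that end minus $\alpha_k\pm\pi/2$. The \emph{data} are $z$, the prescribed angles and the offsets. Let $A=(\partial G_i/\partial\alpha_k)$ be the square tridiagonal matrix of derivatives in the unknowns. Distances between chains are measured in the supremum norm.

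\begin{lemma}\label{le.continuation}
There are $c_0>0$ and $\lambda<1$ such that, within distance $c_0$ of any chain,
\begin{equation}\label{eq.dominant}
-A_{kk}\ge\frac12+\sum_{i\ne k}|A_{ik}|\qquad\text{and}\qquad|(A^{-1})_{ik}|\le C\lambda^{|i-k|}.
\end{equation}
Moreover,
\begin{enumerate}
\item when the data vary by at most $c$, a chain has a locally unique continuation as a solution of $G=0$, and the first two derivatives of each $\alpha_i$ in the data are bounded by $C$;
\item if two chains with the same scatterers and signs are within distance $c_0$, and their data differ only in the offsets $g,\tilde g$ at the end $k$, then
$|\alpha_i-\tilde\alpha_i|\le C\lambda^{|i-k|}|g-\tilde g|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau_i$ be the length of the arc from $q_i$ to $q_{i+1}$. Put $w_i=R(\alpha_i)\cos\varphi_i\ge0$, and $w_i=0$ at a tangent end. We compute up to errors $O(|t|)$. Since $q'=Re^\perp$, the direction of this arc has derivatives $-w_i/\tau_i$ and $-w_{i+1}/\tau_i$ in $\alpha_i$ and $\alpha_{i+1}$. For $0<k<n$ this gives
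\[
-A_{kk}=2+\frac{w_k}{\tau_{k-1}}+\frac{w_k}{\tau_k},\qquad
-A_{k-1,k}=\frac{w_k}{\tau_{k-1}},\qquad -A_{k+1,k}=\frac{w_k}{\tau_k},
\]
with the rows of fixed ends omitted. The column of a tangent end has $-1$ on the diagonal and zeros elsewhere. Each $G_i$ involves at most three angles, and its derivatives up to order three in the angles and the data are bounded, because $p\in C^4$. The first inequality in \eqref{eq.dominant} follows for small $t$ and $c_0$.

Write $A=(I-Q)A_0$, where $A_0$ is the diagonal part. Then $Q$ has norm at most some $\lambda<1$ on $\ell^1$, and $(Q^l)_{ik}=0$ for $l<|i-k|$. The Neumann series gives the second inequality. In particular, $A^{-1}$ is uniformly bounded on $\ell^\infty$, and (1) follows from the implicit function theorem in that norm.

For (2), integrate the derivative of $G$ along the segment joining the two chains. The averaged matrix satisfies the first inequality in \eqref{eq.dominant}, hence also the second. The offset enters only the two equations nearest to its end.
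\end{proof}

The singular behaviour of the collision map appears only through the cosines in the next formulas.

\begin{lemma}\label{le.weights}
The following hold, where $V$ denotes a function whose first two derivatives in the data are bounded by $Cn$.
\begin{enumerate}
\item On chains with two fixed ends, the measure $m$ of the initial vector is $W\,d\alpha_0\,d\alpha_n$, with $W=e^V\prod_{i=0}^n\cos\varphi_i$.
\item If the first end is tangent and the last is fixed, then $|\partial\alpha_0/\partial\alpha_n|=e^V\prod_{i=1}^n\cos\varphi_i$.
\item Suppose that both ends are fixed, and that the arc from $q_k$ to $q_{k+1}$ has a gap $|g|\le g_0$ with tangency point $\beta$. Along the continuation, for $b\in C^4(S)$,
\begin{equation}\label{eq.gap}
\big|\partial_pg\cdot b+b(\beta)\big|\le C\sum_{i=0}^n\lambda^{|i-k|}\big(|b(\alpha_i)|+|b'(\alpha_i)|\big).
\end{equation}
\end{enumerate}
\end{lemma}

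\begin{proof}
Sliding the endpoint of an arc along the arc does not change its initial direction. Therefore, for all small $t$ and with no error term,
\begin{equation}\label{eq.super}
\partial_{\alpha_i}\theta^+(q_{i-1},q_i)=-a_iR(\alpha_i)\cos\varphi_i,
\end{equation}
where $a_i$ is a smooth function of the arc, close to $1/\tau_{i-1}$. The density in (1) is a normalising constant times $R(\alpha_0)\cos\varphi_0\,|\partial\theta^+(q_0,q_1)/\partial\alpha_n|$. By Cramer's rule for a tridiagonal matrix, the last factor is the product of the absolute values of \eqref{eq.super} over $1\le i\le n$, divided by $|\det A|$. The same holds for the derivative in (2). The first two derivatives of $\log|\det A|$ have the form $\operatorname{tr}(A^{-1}A')$ and $\operatorname{tr}(A^{-1}A''-A^{-1}A'A^{-1}A')$. They are $O(n)$ by Lemma~\ref{le.continuation}. This proves (1) and (2).

For (3), the unknown angles have derivative $-A^{-1}(\partial_pG\cdot b)$, and $\partial_pG_i\cdot b$ involves only the values of $b$ and $b'$ at $\alpha_{i-1},\alpha_i,\alpha_{i+1}$. So the derivatives of $q_k$ and $q_{k+1}$ are bounded by the right side of \eqref{eq.gap}. The motion of the nearly tangent scatterer contributes $-b(\beta)$.
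\end{proof}

\section{Nearly tangent trajectories}\label{se.tangent}

Here we prove three properties of nearly tangent trajectories. They rarely have a second near tangency, their tangency points do not concentrate, and for almost every table they rarely return soon to the tangency point. We write $\kappa\in(0,1]$ for an exponent, depending on $p_0$, that is small enough for Lemmas~\ref{le.second} and~\ref{le.spread}.

\subsection{Second tangencies}

Let $x$ be a vector based on a scatterer $O$, or within distance $g_0$ of its boundary. Its \emph{clearance} $\Delta(x)$ is the least absolute value of the gaps between the forward free arc of length $L'$ from $x$ and the neighbours of $O$. The function $\Delta$ is Lipschitz. Rotating $x$ changes a small gap at a rate bounded away from zero, so
\begin{equation}\label{eq.clear}
m\{\Delta\le\delta\}\le C\delta .
\end{equation}
All vectors within distance $c\Delta(x)$ of $x$ hit the same scatterer next, and the cosine at that collision is at least $c\Delta(x)$.

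Given $x_0=x_\pm(\beta,g)$, let $x_1,x_2,\dots$ be the outgoing vectors at the successive collisions of its trajectory. The scatterer near which it starts is ignored during the first flight.

\begin{lemma}\label{le.second}
For $|g|\le g_0/2$, $\delta>0$ and $n\ge1$,
\[
\big|\{\beta:\Delta(x_k)\le\delta\text{ for some }0\le k\le n\}\big|\le Cn^2e^{\eta n}\delta^\kappa .
\]
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. Put $\delta_k=\max\{\delta,\delta^{1/2}\lambda^k\}$. For $k\le n$, let $S_k$ be the set of $\beta$ for which $k$ is the first index with $\Delta(x_k)\le\delta_k$. These sets cover the set in the statement. We estimate them in two ways.

Each $\beta\in S_k$ gives a chain of length $k+1$ with two tangent ends, whose last offset is at most $\delta^{1/2}$ in absolute value. These chains fall into at most $C^{k+1}$ classes, each with given scatterers and signs and with diameter less than $c_0$. By Lemma~\ref{le.continuation}(2), $\beta$ varies by at most $C\delta^{1/2}$ in each class. Hence
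\begin{equation}\label{eq.short}
|S_k|\le C^{k+1}\delta^{1/2}.
\end{equation}

Now let $k\ge1$, and regard the first $k$ flights as a chain with a tangent first end and with $\alpha_k$ fixed. Continue it to the offset $g+u$, where $|u|\le u_0=c\delta^{1/2}/n$. Each $x_i$ moves by at most $C\lambda^i|u|$, which is a small multiple of $\delta_i/n$. Since $\Delta(x_i)>\delta_i$ for $i<k$, the continued chain is again a trajectory, and it has $\Delta(x_k)\le2\delta_k$. Each of $\cos\varphi_1,\dots,\cos\varphi_k$ changes by a factor $1+O(1/n)$.

The resulting map of tangency points is injective on $S_k$, by local uniqueness of continuations. By Lemma~\ref{le.weights}(2), its derivative is bounded above and below. The map $(\beta,g+u)\mapsto x_k$ has bounded multiplicity. Integrating in $u$ and using \eqref{eq.flux} and \eqref{eq.clear}, we get $u_0|S_k|\le Ce^{\eta n}\delta_k$, that is,
\begin{equation}\label{eq.long}
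|S_k|\le Cne^{\eta n}\max\{\delta^{1/2},\lambda^k\}.
\end{equation}
Use \eqref{eq.short} when $C^{k+1}\le\delta^{-1/4}$ and \eqref{eq.long} otherwise, and sum over $k$.
\end{proof}

\subsection{Distribution of tangency points}

For an interval $I\subset S$, let $Y(h,I)$ be the set of outgoing vectors whose forward free arc has, with some neighbour, a gap $|g|\le h$ with tangency point in $I$.

\begin{lemma}\label{le.spread}
If $\epsilon$ is small, $0<h\le\epsilon$ and $|I|\le\epsilon$, then for every $k\ge0$,
\[
m\big(T_t^{-k}Y(h,I)\big)\le Ch\epsilon^\kappa .
\]
\end{lemma}

\begin{proof}
Let $K=\lfloor c\log(1/\epsilon)\rfloor$ with $c$ small, and let $\sigma=\epsilon^{1/8}$. If $k<K$, then \eqref{eq.flux} gives the bound $Ce^{\eta K}h\epsilon\le Ch\epsilon^{1/2}$. If $k\ge K$, then by (F2) it suffices to estimate $|\Gamma\cap T_t^{-K}Y(h,I)|$ for a graph $\Gamma$ as in (F2).

A point of this set gives a chain of length $K+1$ whose last end is tangent, with offset $|g|\le h$. We treat $\alpha_0$ as an unknown, with the equation
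\[
G_0=\theta^+(q_0,q_1)-\alpha_0-\varphi_\Gamma(\alpha_0)=0 .
\]
Up to $O(|t|)$, the new column has entries $-A_{00}=1+\varphi_\Gamma'+w_0/\tau_0$ and $-A_{10}=w_0/\tau_0$. So \eqref{eq.dominant} and Lemma~\ref{le.continuation}(2) remain valid. We split the chains according to the size of $\Pi=\prod_{i=1}^K\cos\varphi_i$.

\smallskip\noindent\emph{Chains with $\Pi<\sigma$.}
The offset enters only $G_K$ and $G_{K+1}$, and \eqref{eq.dominant} implies $|\det A|\ge2^{-K-2}$. Cramer's rule and \eqref{eq.super} give $|\partial\alpha_0/\partial g|\le C^K\sigma$. The chains fall into at most $C^K$ classes, in each of which $g$ determines the chain. So their initial points have measure at most $C^{2K}\sigma h\le h\epsilon^{1/16}$.

\smallskip\noindent\emph{Chains with $\Pi\ge\sigma$.}
Fix the last two scatterers and the sign, for which there are boundedly many choices. We follow two such chains backwards from their last vectors, which are $C\epsilon$-close. Suppose that at some stage the vectors are at distance $u\le\epsilon^{3/4}$. If they next hit different scatterers, then the earlier of these scatterers is hit by one trajectory and missed by the other. That collision has cosine at most $C\sqrt u<\sigma$, which is impossible at the indices $1,\dots,K$. So they hit the same $O_i$, and their distance grows by a factor at most $C/\cos\varphi_i$. By induction the distance remains at most $C^{K+1}\epsilon/\sigma\le\epsilon^{3/4}$ down to the index $1$.

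After fixing also $O_0$, the initial points differ by at most $C\epsilon^{3/8}$. Thus these chains form boundedly many classes of diameter less than $c_0$. By Lemma~\ref{le.continuation}(2), their initial points have measure at most $C\lambda^Kh$.
\end{proof}

\subsection{Early returns}

Let $t=0$, and consider chains of any length $k\ge1$ with a tangent first end of offset zero and a fixed last end. Here consecutive scatterers need only be distinct. Locally, the tangency point $\beta=\alpha_0$ is a function of $\alpha_k$. We call the table \emph{nondegenerate} if no such chain has both $\beta'(\alpha_k)=1$ and $\beta''(\alpha_k)=0$.

\begin{lemma}\label{le.generic}
Almost every $p\in\Tab^r$ is nondegenerate.
\end{lemma}

\begin{proof}
There are countably many choices of $k$, of the scatterers and of the sign, so we fix one. The corresponding degenerate tables form a relatively closed set. Let $\mathcal P$ be the space of functions that are trigonometric polynomials of degree at most $k+1$ on each circle. Fix $p\in C^r(S)$. Consider the pairs formed by $b\in\mathcal P$ with $p+b\in\Tab^r$ and a chain for $p+b$ with $\cos\varphi_1,\dots,\cos\varphi_k>0$. They form a manifold with local coordinates $(b,\alpha_k)$. By Lemma~\ref{le.weights}(2), this manifold contains all the chains with $\beta'=1$, and $\beta'$ is a $C^2$ function on it. We claim that this function has no critical points.

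Vary $\beta$ at unit speed, and let $y$ and $y'$ be the width and the divergence of the resulting beam. Initially $(y,y')=(0,1)$. A flight replaces $y$ by $y+\tau_iy'$, and a reflection replaces $y'$ by $y'+2y/w_i$. At the last point, $|\beta'|=w_k/y$. So $\log|\beta'|$ has positive derivative in $R(\alpha_k)$ and nonnegative derivatives in the other radii.

On each circle, let $b_*$ be the product of the factors $1-\cos(\alpha-\alpha_i)$ over the distinct points among $\alpha_0,\dots,\alpha_k$ lying on it. Then $b_*\in\mathcal P$, and $b_*=b_*'=0<b_*''$ at all these points. Adding a small positive multiple of $b_*$ preserves the chain and increases all its radii. This proves the claim.

By the parametric transversality theorem, for Lebesgue almost every such $b$ the number $1$ is a regular value of $\alpha_k\mapsto\beta'$. So normalised Lebesgue measure on a ball of $\mathcal P$ shows that the degenerate set is shy.
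\end{proof}

\begin{lemma}\label{le.return}
Let $p_0$ be nondegenerate and $k_0\ge1$. For every $z$ near $(0,p_0)$ and every small $\epsilon$, there are at most $C$ intervals of length $C\epsilon^{1/2}$ with the following property. If $\beta$ lies outside them and $|g|\le\epsilon$, then none of the first $k_0$ forward or backward collisions of $x_\pm(\beta,g)$ occurs within distance $3\epsilon$ of $\beta$ in $S$.
\end{lemma}

\begin{proof}
At $z=(0,p_0)$ and $g=0$, the chains of length $k\le k_0$ through neighbouring scatterers form a compact set. Cover it by finitely many neighbourhoods, in each of which the solutions are parametrised by $\alpha_k$, and either $|\beta'-1|\ge c$ throughout or $|\beta''|\ge c$ throughout. For nearby $z$ and $g$, these inequalities persist and all chains lie in these neighbourhoods. Replacing $g$ by $0$ changes $\beta(\alpha_k)$ by $O(\epsilon)$. In each neighbourhood, the set where $|\beta(\alpha_k)-\alpha_k|\le C\epsilon$ is covered by two intervals of length $C\epsilon^{1/2}$. Their $C\epsilon$-neighbourhoods contain the corresponding points $\beta$. The same argument applies in reversed time.
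\end{proof}

\section{Random averaging}\label{se.average}

Here we prove Theorem~\ref{th.average}. Put $u_\omega=\Psi_\omega(g_\omega(\xi))$, so that
\[
\mathbb E\,U^{2N}=\int\mathbb E\prod_{k=1}^{2N}u_{\omega_k}\,dP(\omega_1)\cdots dP(\omega_{2N}).
\]
Call an index $k$ \emph{free} for a tuple if none of the functions $g_{\omega_l}$ with $l\ne k$ depends on $\xi_{i(\omega_k)}$.

Suppose that $k$ is free, and condition on all variables other than $\xi_{i(\omega_k)}$. By (B2), $g_{\omega_k}(\xi)$ has a conditional density whose derivative of order $M$ is bounded by $C_M\ell^{-M-1}$. By (B1) and Taylor's formula, the conditional expectation of $u_{\omega_k}$ is at most $C_M(h/\ell)^M$ in absolute value. Hence
\[
\Big|\mathbb E\prod_lu_{\omega_l}\Big|\le C_M(h/\ell)^M\,\mathbb E\prod_{l\ne k}\mathbf 1\{|g_{\omega_l}(\xi)|\le h\}.
\]
By (B3) and $P(\Xi)\le1$, the tuples with a free index contribute at most $2NC_M(h/\ell)^MH^{2N-1}$.

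If no index is free, there is a map $F$ of $\{1,\dots,2N\}$ into itself, without fixed points, such that $g_{\omega_{F(k)}}$ depends on $\xi_{i(\omega_k)}$ for every $k$. There are at most $(2N)^{2N}$ such maps. Fix one, and delete one arrow $k\to F(k)$ from each of its cycles. The cycles are disjoint and have length at least two, so we are left with a forest having at least $N$ arrows.

Now fix $\xi$, and bound each $|u_{\omega_k}|$ by $\mathbf 1\{|g_{\omega_k}(\xi)|\le h\}$. Keep only the conditions given by the remaining arrows, and integrate from the leaves towards the roots. By (B3), each root contributes at most $H$ and every other vertex at most $\gamma H$. The result is at most $H^{2N}\gamma^N$. Summing over $F$ completes the proof. \qed

\section{Linear response}\label{se.response}

In this section we prove Theorem~\ref{th.main}. Fix a nondegenerate $p_0\in\Tab^r$. Choose $k_0$ so that $C\sum_{|i|\ge k_0}\lambda^{|i|}\le1/2$, where $C$ is the constant in \eqref{eq.gap}. Choose $r_0>0$ so that the preceding estimates hold for $\|p-p_0\|_{C^4}<3r_0$ and small $t$. We write $\Lambda_n^p$ when the table needs to be indicated.

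\subsection{Random deformations}

For each large integer $j$, set
\[
h=2^{-j},\qquad\ell=h^{1-\kappa/16},\qquad\rho=h^{1-\kappa/8},\qquad
\epsilon=\epsilon_j=\begin{cases}h^{\kappa/(32r)},&r<\infty,\\ 2^{-\sqrt j},&r=\infty.\end{cases}
\]
In both cases, $\epsilon_j$ decays faster than any power of $j$.

Take a maximal $\epsilon$-separated set of \emph{centres} in $S$. For each centre and each integer $1\le l\le j^2$, choose a smooth bump $b:S\to[0,1]$ that equals $1$ within distance $\epsilon(1+(l-\frac12)/j^2)$ of the centre and vanishes beyond distance $\epsilon(1+l/j^2)$. We may require that $\|b\|_{C^k}\le C_k(j^2/\epsilon)^k$ for all $k$. For a given centre, the $j^2$ sets $\{b'\ne0\}$ are disjoint. Enumerate all the bumps as $(b_i)_{i\in\mathbb I}$, take $\xi$ as in Theorem~\ref{th.average}, and put
\[
\mathbf b_j=\sum_{i\in\mathbb I}\xi_ib_i .
\]
For every finite $k\le r$ and all large $j$,
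\begin{equation}\label{eq.size}
\|\mathbf b_j\|_{C^k}\le C_kj^{2+2k}\epsilon^{-k}\ell\le\rho .
\end{equation}

Let $D=3d+6$ and fix an integer $M\ge16(3D+3)/\kappa$. Choose a smooth function $\chi$ supported in the unit ball of $\R^d$, with integral $1$ and with vanishing moments of orders $1,\dots,M$. Write $\chi_h=h^{-d}\chi(\cdot/h)$, $\psi=\chi-\chi_2$ and $\psi_h=\chi_h-\chi_{2h}$. The moments of $\psi$ of orders $0,\dots,M$ vanish.

Given $a\in\mathbb N$, choose $t_a>0$ so small that, for $|t|\le2t_a$, the preceding estimates hold and
\begin{equation}\label{eq.eta}
e^{2\eta aj}\le h^{-\kappa/16}.
\end{equation}
This is possible because $\eta=O(|t|)$. Constants may now depend on $a$.

\begin{proposition}\label{pr.scale}
For all sufficiently large $j$ and every $p$ with $\|p-p_0\|_{C^4}<2r_0$, the following holds with probability at least $1-2^{-j}$:
\begin{equation}\label{eq.scale}
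\big\|(\Lambda_n^{p+\mathbf b_j}*\psi_h)(t)\big\|\le h\,\epsilon_j^{\kappa/9}\qquad\text{for all }|t|\le t_a\text{ and }1\le n\le aj .
\end{equation}
\end{proposition}

The proof occupies the next two subsections.

\subsection{Reduction to single tangencies}

Fix $p$, $t$ and $n$ as in the proposition, and put $z_0=(t,p)$. Let $Z$ be the set of parameters $(t',p+\mathbf b_j)$ with $|t'-t|\le2h$ and $\xi\in[-\ell,\ell]^{\mathbb I}$. By \eqref{eq.size} and Lemma~\ref{le.continuation}, any chain with fixed ends can be continued over all of $Z$. Its cosines and gaps then vary by less than $C_1\rho$, for some constant $C_1$.

Let $\Xi^*$ be the set of chains of length $n$ at $z_0$, with fixed ends, whose cosines are at least $2nC_1\rho$ and whose gaps are at least $-C_1\rho$. Give it the measure $P=W(z_0)\,d\alpha_0\,d\alpha_n$. For $\omega\in\Xi^*$ and $z\in Z$, let $\Phi_\omega(z)$ be the integral of $\Phi$ along the last arc of the continued chain, and let $W_\omega(z)=W(z)/W(z_0)$. Lemma~\ref{le.weights} gives $C^{-1}\le W_\omega\le C$.

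Put $\sigma=\rho^{1/2}$. We call $\omega\in\Xi^*$ \emph{regular} if one of its gaps lies in $[-C_1\rho,C_1\rho]$, while all its other gaps and all its cosines are at least $\sigma$. Let $\Xi$ be the set of regular chains. For $\omega\in\Xi$, let $\beta_\omega$ be the tangency point of the small gap at $z_0$. Write the first order Taylor polynomial of this gap at $z_0$ as
\[
g_\omega(\xi)+v_\omega\cdot(t'-t).
\]
Here $g_\omega$ is affine, $|v_\omega|\le C$, and the remainder is $O(\rho^2)$ on $Z$. Define
\[
\Psi_\omega(x)=\int\mathbf 1\{x-h\,v_\omega\cdot y>0\}\,\psi(y)\,dy .
\]

\begin{lemma}\label{le.reduction}
For large $j$ we have $P(\Xi)\le1$ and, for all $\xi$ and all $\|\Phi\|_{C^2}\le1$,
\[
(\Lambda_n^{p+\mathbf b_j}*\psi_h)(t)\Phi=\int_\Xi\Phi_\omega(z_0)\,\Psi_\omega(g_\omega(\xi))\,dP(\omega)+O(h^{1+\kappa/8}).
\]
\end{lemma}

\begin{proof}
By \eqref{eq.flux}, at any parameter the trajectories of length $n$ having a cosine at most $u$ have measure at most $Cne^{\eta n}u^2$. Continuation is injective, and every trajectory at $z\in Z$ whose cosines exceed $3nC_1\rho$ is the continuation of an element of $\Xi^*$. Hence, writing $\Lambda_n(z)$ for the functional at the parameter $z$,
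\begin{equation}\label{eq.represent}
\Lambda_n(z)\Phi=\int_{\Xi^*}\Phi_\omega(z)W_\omega(z)\,\mathbf 1\{\text{all gaps are positive at }z\}\,dP+O(n^3e^{\eta n}\rho^2).
\end{equation}
We split the integral into three parts.

\smallskip\noindent\emph{Chains whose gaps all exceed $C_1\rho$.}
For these the indicator equals $1$ on $Z$. If $u_\omega$ is the least cosine at $z_0$, then Lemma~\ref{le.weights} bounds the second derivatives of $\Phi_\omega W_\omega$ in $t'$ by $Cn^2u_\omega^{-2}$. These chains are trajectories at $z_0$, so the integral of $u_\omega^{-2}$ over them is at most $Cne^{\eta n}\log(1/\rho)$. Since $\psi$ annihilates affine functions, their contribution after convolution is $O(n^3e^{\eta n}h^2\log(1/\rho))$.

\smallskip\noindent\emph{Chains that have a gap at most $C_1\rho$ and are not regular.}
When the indicator equals $1$, such a chain gives a trajectory at $z$ with a gap in $(0,2C_1\rho]$, and with another gap or a cosine at most $2\sigma$. Starting from the vector $x_\pm(\beta,g)$ of the first gap, we therefore find a clearance at most $C\sigma$ within $n$ collisions, in forward or reversed time. Apply Lemma~\ref{le.second}, integrate in $g$, use \eqref{eq.flux}, and sum over the $n$ possible arcs. The contribution is $O(n^3e^{2\eta n}\rho\sigma^\kappa)$ at every $z\in Z$.

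\smallskip\noindent\emph{Regular chains.}
At any $z\in Z$, a regular chain is determined by the vector $x_\pm(\beta,g)$ of its small gap and the index of the arc containing it. By \eqref{eq.flux}, those whose small gap at $z$ lies in $[-u,u]$ have $P$-measure at most $Cne^{\eta n}u$. In particular, $P(\Xi)\le Cne^{\eta n}\rho\le1$. Since $W_\omega=1+O(n\rho/\sigma)$, replacing $\Phi_\omega(z)W_\omega(z)$ by $\Phi_\omega(z_0)$ costs $O(n^2e^{\eta n}\rho\sigma)$. Replacing the small gap by its Taylor polynomial changes the indicator only if that gap is $O(\rho^2)$, which costs $O(ne^{\eta n}\rho^2)$. After these replacements, convolution gives exactly the integral in the statement.

\smallskip
All the errors are $O(j^4e^{2\eta n}\rho^{1+\kappa/2})$. Since $\rho^{1+\kappa/2}\le h^{1+\kappa/4}$, the result follows from \eqref{eq.eta}.
\end{proof}

\subsection{Cancellation at one scale}

We now prove Proposition~\ref{pr.scale}. The functions $\Psi_\omega$ are uniformly bounded. Since $\int\psi=0$, they vanish outside $[-C_2h,C_2h]$ for some constant $C_2$.

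Suppose that $\omega\in\Xi$ and $|g_\omega(\xi)|\le C_2h$. At the parameter $(t,p+\mathbf b_j)$, the continued chain has a gap $O(h)$ whose tangency point is within $C\rho\le\epsilon$ of $\beta_\omega$. It is a true trajectory up to the start of the arc with that gap. It is determined by its initial vector, the index of that arc and the nearly tangent scatterer. Lemma~\ref{le.spread} thus gives, for every $\xi$ and every interval $I$ with $|I|\ge\epsilon$,
\begin{equation}\label{eq.frostman}
P\{\omega\in\Xi:|g_\omega(\xi)|\le C_2h,\ \beta_\omega\in I\}\le Cjh\,|I|^\kappa .
\end{equation}
For long intervals, this follows by subdivision.

Remove from $\Xi$ the chains for which $\beta_\omega$ lies in the intervals of Lemma~\ref{le.return} for $z_0$. By \eqref{eq.frostman}, this changes the integral in Lemma~\ref{le.reduction} by $O(jh\epsilon^{\kappa/2})$. Let $U(\Phi)$ be the remaining integral. For real $\Phi$ with $|\Phi|\le1$, we verify the assumptions of Theorem~\ref{th.average}, with $C_2h$ in place of $h$, for the functions $C_3^{-1}\Phi_\omega(z_0)\Psi_\omega$. Here $C_3$ is a constant that makes them bounded by $1$.

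\medskip\noindent(B1): For $0\le k<M$, integration by parts gives
\[
\int x^k\Psi_\omega(x)\,dx=-\frac1{k+1}\int(h\,v_\omega\cdot y)^{k+1}\psi(y)\,dy=0 .
\]

\medskip\noindent(B2): Choose a centre within $\epsilon$ of $\beta_\omega$. The chain has $n+1<j^2$ collision points, so some bump with this centre has zero derivative at all of them. Let $i(\omega)$ be the first index obtained in this way. The bump $b_{i(\omega)}$ equals $1$ at $\beta_\omega$ and is supported within $3\epsilon$ of it. By Lemma~\ref{le.return}, it vanishes at the $k_0$ nearest collisions on each side of the small gap. By \eqref{eq.gap} and the choice of $k_0$,
\[
\big|\partial g_\omega/\partial\xi_{i(\omega)}+1\big|\le1/2 .
\]

\medskip\noindent(B3): By \eqref{eq.frostman}, the first inequality holds with $H=Cjh$. Suppose that $g_{\omega'}$ depends on $\xi_{i(\omega)}$. By \eqref{eq.gap}, the support of $b_{i(\omega)}$ then contains $\beta_{\omega'}$ or a collision point of $\omega'$. So $\beta_\omega$ lies in one of $n+2$ intervals of length $6\epsilon$ determined by $\omega'$. By \eqref{eq.frostman}, the second inequality holds with $\gamma=\epsilon^{\kappa/2}$ for large $j$.

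\medskip
Let $N$ be the least integer with $\gamma^{N/4}\le h^D$. For large $j$ we have $N\le Cj$, $(2N)^2\le\gamma^{-1/4}$ and $\gamma^{-N/2}\le h^{-2D-1}$. Theorem~\ref{th.average}, Markov's inequality and the choice of $M$ give
\begin{equation}\label{eq.tail}
\mathbb P\big\{|U(\Phi)|>C_3H\gamma^{1/4}\big\}\le(2N)^{2N}\gamma^{N/2}+CNH^{-1}\gamma^{-N/2}h^{3D+3}\le2h^D .
\end{equation}

Apply \eqref{eq.tail} to all $n\le aj$, to all $t$ in an $h^3$-net of the ball $|t|\le t_a$, and to the real and imaginary parts of all characters of the torus $X$ of frequency at most $1/h$. There are $O(jh^{-3d-3})$ cases. So with probability at least $1-h$, we have $|U(\Phi)|\le C_3H\gamma^{1/4}$ in all of them. For the other characters we use the deterministic bound $CH$.

Since $X$ has dimension three, the Cauchy--Schwarz inequality gives
\[
\sum_k(1+|k|)^{1/4}|\widehat\Phi(k)|\le C\|\Phi\|_{C^2}.
\]
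On the above event, therefore, $|U(\Phi)|\le CH(\gamma^{1/4}+h^{1/4})$ whenever $\|\Phi\|_{C^2}\le1$. By Lemma~\ref{le.reduction}, the left side of \eqref{eq.scale} is $O(jh\epsilon^{\kappa/8})$ at the points of the net. It is Lipschitz in $t$ with constant $C/h$, so the same bound holds on the whole ball. This proves Proposition~\ref{pr.scale}. \qed

\subsection{Proof of Theorem~\ref{th.main}}

Take the deformations $\mathbf b_j$ independent for different $j$, and let $\mathbf b$ be their sum over all large $j$. By \eqref{eq.size}, the series converges in $C^r(S)$ uniformly in the coefficients. So the law of $\mathbf b$ has compact support.

Let $\mathcal U=\{p\in C^r(S):\|p-p_0\|_{C^4}<r_0\}$. Let $\mathcal N_{a,j}$ be the set of $p\in\mathcal U$ for which the estimate
\begin{equation}\label{eq.good}
\|(\Lambda_n^p*\psi_h)(t)\|\le h\,\epsilon_j^{\kappa/9}\qquad(h=2^{-j},\ |t|\le t_a,\ 1\le n\le aj)
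\end{equation}
fails. By dominated convergence, $\Lambda_n^p(t)$ is norm continuous in $(t,p)$, so this is a Borel set.

Fix any $p_1\in C^r(S)$, and condition on the $\mathbf b_i$ with $i\ne j$. If $p_1+\mathbf b\in\mathcal U$ and $j$ is large, then $p_1+\mathbf b-\mathbf b_j$ is within $2r_0$ of $p_0$. Proposition~\ref{pr.scale} therefore gives $\mathbb P\{p_1+\mathbf b\in\mathcal N_{a,j}\}\le2^{-j}$. By the Borel--Cantelli lemma, the set $\limsup_j\mathcal N_{a,j}$ is shy.

Countably many neighbourhoods $\mathcal U$ cover the nondegenerate tables. Discard the above shy sets for all these neighbourhoods and all $a\in\mathbb N$. Discard also the degenerate tables, using Lemma~\ref{le.generic}. Let $p$ be a remaining table, and choose $a$ with $\zeta^a\le1/4$, where $\zeta$ is given by (F1) for $p$. Then \eqref{eq.good} holds for all large $j$. Taking $n=aj$ and using \eqref{eq.mixing}, we obtain on a fixed ball around $t=0$
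\begin{equation}\label{eq.final}
\|\Lambda*\psi_h\|\le Ch\,\epsilon_j^{\kappa/9}.
\end{equation}

We have $\chi_h*\chi_h-\chi_{2h}*\chi_{2h}=\psi_h*(\chi_h+\chi_{2h})$, and $\Lambda$ is continuous by \eqref{eq.mixing}. So, on a smaller ball and for any large $j_1$,
\begin{equation}\label{eq.series}
\Lambda=\Lambda*\chi_{2^{-j_1}}*\chi_{2^{-j_1}}+\sum_{j>j_1}(\Lambda*\psi_{2^{-j}})*(\chi_{2^{-j}}+\chi_{2^{1-j}}).
\end{equation}
By \eqref{eq.final}, the term of index $j$ has first derivative $O(\epsilon_j^{\kappa/9})$ and second derivative $O(2^j\epsilon_j^{\kappa/9})$. The first bounds are summable, so $\Lambda$ is $C^1$. If $r<\infty$, then $\epsilon_j^{\kappa/9}=2^{-\delta j}$ for some $\delta\in(0,1)$, and
\[
\|D\Lambda(t)-D\Lambda(t')\|\le C\sum_j2^{-\delta j}\min\{1,2^j|t-t'|\}\le C|t-t'|^\delta .
\]
The mean free path $\Lambda(t)1$ is bounded away from zero, so the same conclusions hold for $\mu_t$. This proves (1).

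For (2), let $n$ be large and take $j_1=\lceil n/a\rceil$. By \eqref{eq.good}, the expansion \eqref{eq.series} and the bounds on its terms also hold for $\Lambda_n$, which is therefore $C^1$. Comparing the first terms of the two expansions by means of \eqref{eq.mixing}, we find
\[
\|D\Lambda_n-D\Lambda\|\le C\,2^{n/a}\zeta^n+C\sum_{j>n/a}\epsilon_j^{\kappa/9}.
\]
The right side tends to zero, exponentially fast if $r<\infty$. \qed

\end{document}
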